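\documentclass[runningheads,a4paper]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\FOt}{\mbox{$\mathrm{FO}^2$}}
\newcommand{\Ct}{\mbox{$\mathrm{C}^2$}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\nav}{\tau_{nav}}
\newcommand{\com}{\tau_{com}}
\newcommand{\Step}{\mathrm{Step}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\net}{\mathrm{net}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\ri}{\operatorname{ri}}
\newcommand{\head}[1]{\medskip\noindent{\bf #1}}

\begin{document}

\title{Decidability of Two-Variable Logic over Trees with Data Values or Binary Relations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{Two-Variable Logic over Trees with Data Values or Binary Relations}
\institute{}
\maketitle

\begin{abstract}
Satisfiability of two-variable logic over finite unranked trees, with the child and next sibling relations and their transitive closures, is known to be \textsc{ExpSpace}-complete. Decidability has remained open for two extensions: the logic over \emph{data trees}, which has an additional equivalence relation, and the logic with counting quantifiers and arbitrary additional binary relations. We prove that both are decidable, even with counting quantifiers, document order and a regular constraint on the tree. We translate them to a class of counter systems over unranked trees and show that non-reachability in these systems is always witnessed by a semilinear inductive invariant. The class contains both branching and pushdown vector addition systems.
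\end{abstract}

\section{Introduction}

The two-variable fragment of first-order logic, \FOt{}, has a \textsc{NExpTime}-complete satisfiability problem over arbitrary structures \cite{GKV} and over words \cite{EVW}. Charatonik, Kiero\'nski and Mazowiecki \cite{CKM} studied it over finite unranked trees with the child relation $\downarrow$, the next sibling relation $\rightarrow$, and their transitive closures. They proved that it is \textsc{ExpSpace}-complete. The same was found independently by Benaim, Benedikt, Lenhardt and Worrell; see the joint paper \cite{BBCKLMW}.

Two extensions of this logic have resisted analysis. The first adds an equivalence $\sim$, which models equality of data values in XML documents. Boja\'nczyk, Muscholl, Schwentick and Segoufin \cite{BMSS} proved decidability in the absence of the transitive closures. They left the full logic open, and showed that it is at least as hard as reachability in branching vector addition systems with states (BVASS). Jacquemard, Segoufin and Dimino \cite{JSD} later related it to reachability in an extended model, EBVASS, whose decidability they left open. The second extension is due to Bednarczyk, Charatonik and Kiero\'nski \cite{BCK}. They showed that the \textsc{ExpSpace} bound survives the addition of either counting quantifiers or uninterpreted binary symbols. With both, the problem is again at least as hard as BVASS reachability.

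Bizi\`ere, Leroux and Sutre \cite{BLS1} have recently proved BVASS reachability decidable, and Guttenberg, Keskin and Meyer \cite{GKM} have done the same for pushdown vector addition systems. We know of no reduction of either logic to these models. The logics can match unboundedly many objects of one subtree with objects of another. They can also run, along every sequence of siblings, private counters that must end at zero.

In this paper we prove that both extensions are decidable (Theorem~\ref{t:logic}). We translate them directly, without the reduction of \cite{JSD}, to \emph{hedge systems}, a counter model with the two features just described. We then show that hedge systems have semilinear inductive invariants (Theorem~\ref{t:inv}). This extends the main theorem of \cite{BLS1}, decides reachability in EBVASS, and gives a new proof for pushdown vector addition systems. The \textsc{ExpSpace} bound cannot be retained, since both logics encode reachability in vector addition systems, which is Ackermann-hard \cite{CO,Ler21}. Our algorithm is enumerative, and we obtain no upper bound on its complexity.

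Several of our tools come from earlier work. Deciding reachability by semilinear invariants is Leroux's method \cite{Ler11,Ler12}. Forward-only constructions, and the study of one branch with derivable side premises, appear in \cite{BLS3,BLS1}. Our tame sets are a non-effective variant of the approximable relations of Guttenberg, Czerwi\'nski and Lasota \cite{GCL}, and our treatment of systems without branching is close in content to their results and to Leroux's. The induction on a dimension follows the classical decomposition, as in \cite{LS}. Orderings of runs with amalgamation go back to \cite{Jan,Ler12}. They were extended to BVASS in \cite{BLS2}, where surplus is also moved between subtrees. The new ingredients are the reduction to lower rank for branching rules in Section~\ref{s:inv} and the cone of Lemma~\ref{l:cone}. They need no bound on the branching complexity of derivations.

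\section{Preliminaries}

{\bf Trees and logics.}
Trees are finite, unranked and ordered, and any set of unary symbols may hold at a node. The set $\nav$ consists of $\downarrow$, $\rightarrow$, their transitive closures, and the document order. A node $y$ has one of eleven \emph{positions} relative to $x$. It may be $x$ itself, its parent, its child, or its left or right neighbour. It may be a more distant ancestor, descendant, left sibling or right sibling. Otherwise it is \emph{free}, and lies to the left or to the right of $x$.

We write $\Ct[\tau]$ for two-variable logic with counting quantifiers, arbitrary unary symbols, and binary symbols from $\tau$. Symbols $\sim_j$ denote equivalences, and $\com$ is a set of uninterpreted binary symbols.

\head{Tame and amalgamable sets.}
A \emph{linear set} is $L=b+\N P$, where $b\in\N^m$ and $P$ is a finite list of \emph{periods} in $\N^m$. Its dimension is that of the span of $P$. Finite unions of linear sets are called \emph{semilinear}; they are exactly the sets definable in Presburger arithmetic \cite{GS}. Elements of finite sets are coded by numbers.

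An \emph{interior direction} of $L$ is a combination of all its periods with positive integer coefficients. A set $X$ \emph{fills} $L$ if, for every $x\in L$ and every interior direction $w$, we have $x+nw\in X$ for all large $n$. Note that two sets filling the same $L$ intersect. We call $X$ \emph{tame} if, for every semilinear $S$, the set $X\cap S$ is covered by finitely many linear subsets of $S$ filled by $X$. For example, $\{(m,n):n\le 2^m\}$ is tame. The next lemma is proved in Appendix~\ref{a:tame}.

\begin{lemma}\label{l:tame}
Semilinear sets are tame. Tame sets are closed under finite unions, intersections, products and projections. Two disjoint tame sets are separated by a semilinear set.
\end{lemma}

A set $X\subseteq\N^m$ is \emph{amalgamable} if there are a well-quasi-order (wqo) $\Omega$ and a surjection $f:\Omega\to X$ such that $\{f(\omega')-f(\omega):\omega'\ge\omega\}$ is a submonoid of $\N^m$ for each $\omega$. Linear sets are amalgamable, with $\Omega=\N^P$. Finite unions, products and projections clearly preserve this property. So do intersections: take the pairs with equal images, ordered componentwise.

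\head{Systems.}
Let $W=Q\times\N^d$, with $Q$ a finite set of \emph{states}, be the set of \emph{configurations}. Arithmetic on configurations refers to their vectors, and comparable configurations have the same state. A \emph{rule} is a tuple $(x_1,\dots,x_k;z)$ of configurations, with \emph{premises} $x_i$ and \emph{conclusion} $z$. If $k=0$ then $z$ is an \emph{axiom}, and if $k\ge2$ then the rule is \emph{branching}. A \emph{system} of dimension $d$ is a set of rules that is \emph{monotone}: adding any $u\in\N^d$ to one premise and to the conclusion yields a rule again. We call this \emph{raising} the premise.

For $X\subseteq W$, let $\Gamma(X)$ be the set of conclusions of the rules with all premises in $X$. An \emph{invariant} is a set $I$ with $\Gamma(I)\subseteq I$. The least invariant, denoted $R$, consists of the \emph{derivable} configurations.

A system is \emph{unary} if it has no branching rules, and its axioms and its one-premise rules form tame sets. A \emph{hedge system} is a system whose rules are given by a \emph{reader}. A reader has its own configurations $M=Q'\times\N^e$, an initial configuration, and three relations:
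\begin{itemize}
\item a tame and amalgamable set of \emph{silent transitions}, contained in $M\times M$;
\item a semilinear set of \emph{reading transitions}, contained in $M\times W\times M$;
\item a semilinear \emph{output relation}, contained in $M\times W$.
\end{itemize}
Transitions must be closed under \emph{shifts}, which add the same vector of $\N^e$ to the source and the target. A \emph{run} is a path of transitions from the initial configuration, followed by an output $z$. It defines the rule $(x_1,\dots,x_k;z)$, where the $x_i$ are the \emph{inputs} read along the path. The output relation is unrestricted, so it may test counters for zero. A hedge system is \emph{semilinear} if its silent transitions are.

\section{Finite trees with data values or binary relations}\label{s:logic}

Our main result about logic is the following.

\begin{theorem}\label{t:logic}
Satisfiability over finite trees is decidable for $\Ct[\nav,\sim]$ and for $\Ct[\nav,\com]$. More generally, it is decidable for conjunctions $\mu\wedge\varphi_1\wedge\dots\wedge\varphi_k\wedge\psi$, where $\mu$ is a monadic second-order sentence over $\nav$, each $\varphi_j$ is in $\Ct[\nav,\sim_j]$, and $\psi$ is in $\Ct[\nav,\com]$. The conjuncts may share unary symbols.
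\end{theorem}

We first remove $\psi$, and then translate the remaining conjuncts to a semilinear hedge system. Corollary~\ref{c:dec} in Section~\ref{s:inv} then completes the proof.

\head{Removing binary relations.}
The colouring technique used here is standard for \Ct{}; cf.~\cite{PH,CW}.

\begin{lemma}\label{l:binary}
The problem of Theorem~\ref{t:logic} reduces to its case without $\psi$.
\end{lemma}

\begin{proof}
The usual normal form \cite{PH} replaces $\psi$ by a sentence
\[
\forall x\,\alpha\ \wedge\ \forall x\forall y\,(x{=}y\vee\chi)\ \wedge\ \textstyle\bigwedge_h\forall x\,\exists^{=C_h}y\,(f_h(x,y)\wedge x{\ne}y),
\]
with $\alpha,\chi$ quantifier-free and $f_h$ binary symbols. It implies $\psi$, and every model of $\psi$ with more than $\max_h C_h$ elements expands to a model of it. Smaller trees are checked directly.

Say that $x$ \emph{calls} $y\neq x$ if some $f_h(x,y)$ holds, and put $m=\sum_hC_h$. In a model, link each node to the other nodes that it reaches by one or two calls. This graph has out-degree at most $m+m^2$, so it has a proper colouring with $2(m+m^2)+1$ colours. The \emph{kind} of a node consists of its atomic 1-type, its colour, and the set of colours that it calls. A kind $\kappa$ \emph{addresses} $\kappa'$ if the colour of $\kappa'$ is in this set.

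Suppose that $x$ calls $y$. By the choice of colours, $y$ calls $x$ iff the kind of $y$ addresses that of $x$. In that case $x$ calls no other node of the kind of $y$ and calling $x$ back, since two such nodes would be linked. The \emph{star} of $x$ is the multiset of pairs (atomic 2-type of $(x,y)$, kind of $y$), for the nodes $y$ called by $x$. A 2-type is \emph{silent} if it satisfies $\chi$ in both directions and contains no call. The kinds and stars of a model satisfy the following conditions.
\begin{enumerate}
\item The 1-type in the kind $\kappa$ of a node agrees with its unary symbols and satisfies $\alpha$. Exactly $C_h$ members of its star contain $f_h(x,y)$. In each member $(\beta,\kappa')$, the type $\beta$ extends the two 1-types, satisfies $\chi$ in both directions and contains a call from $x$ to $y$. Moreover $\kappa\ne\kappa'$ and $\kappa$ addresses $\kappa'$. The type $\beta$ contains a call back iff $\kappa'$ addresses $\kappa$. Such a member is called \emph{mutual}, and it is the only one with kind $\kappa'$.
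\item Let $x$ have kind $\kappa$, and let its star have $n$ members with kind $\kappa'$ and position $\theta$, where $\theta$ is not equality. Then at least $n$ nodes of kind $\kappa'$ are in position $\theta$ to $x$. If $(\kappa,\theta,\kappa')$ admits no silent 2-type, there are exactly $n$, except possibly when $\kappa'$ addresses $\kappa$ but not conversely.
\item For each mutual member $(\beta,\kappa')$ and kind $\kappa$, the nodes of kind $\kappa$ having this member are perfectly matched with the nodes of kind $\kappa'$ having the reversed member. Matched nodes are in the position given by $\beta$.
\end{enumerate}

Conversely, let a tree carry kinds and stars satisfying 1--3. Realise the mutual members by the matchings, and the other members by distinct targets, which exist by 2. By 1, no pair of nodes receives two 2-types. If a pair admits no silent type, then the exact count in 2 applies at one of its ends, so the pair has already received a type. Give silent types to all remaining pairs. The result is a model.

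Code kinds and stars by new unary symbols. Conditions 1 and 2 are first-order and can be added to $\mu$. Each matching in 3 is between disjoint sets $A$ and $B$, and is expressed by an \FOt{} sentence with a new equivalence. The sentence says that no class has two nodes of $A$ or two nodes of $B$, and that each node of either set has an equivalent node of the other set in the prescribed position. \qed
\end{proof}

\head{Counting data values.}
As in \cite{BDMSS,JSD}, counters will record how many data values behave in each of finitely many ways.

\begin{lemma}\label{l:data}
From $\mu\wedge\varphi_1\wedge\dots\wedge\varphi_k$ one can compute a semilinear hedge system and a semilinear set $Y$ such that the sentence has a finite tree model iff $R\cap Y\neq\emptyset$.
\end{lemma}

\begin{proof}
Represent $\sim_j$ by giving each node a \emph{value} of sort $j$, with disjoint infinite sets of values for different sorts. Let $K\ge 1$ exceed all numbers in the quantifiers. To \emph{cap} a number is to take its minimum with $K$.

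\smallskip\noindent\emph{Labels.}
The \emph{type} of a node lists its unary symbols and claims a truth value for each subformula of the $\varphi_j$ with at most one free variable. Its \emph{label} consists of its type, a state of a tree automaton for $\mu$ on the first-child/next-sibling encoding, and some claimed counts. For each sort, position $\theta$ and type $\alpha$, it claims the capped number of nodes of type $\alpha$ in position $\theta$ with the \emph{same} value, and the capped number with a \emph{different} value. We allow only labels whose truth values agree with their counts and make every $\varphi_j$ true. By induction on subformulas, it suffices to verify the counts and the run of the automaton.

\smallskip\noindent\emph{Different values.}
A \emph{sample} of a multiset of values is a submultiset that has, for every value $a$, the same capped number of elements other than $a$. There is always a sample of size at most $K+K^2$: take $K$ elements, and for each of them $K$ elements different from it, as far as they exist. A sample of a sample is a sample, and a disjoint union of samples is a sample of the union.

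The \emph{regions} of a node $v$ are the sets of nodes in each of the eleven positions, the set $N(v)$ of proper descendants of its right siblings, and the mirror image of $N(v)$. Let $p$, $f$, $r$ be the parent, first child and right neighbour of $v$. Write $\mathit{sib}$ for right siblings, $\mathit{desc}$ and $\mathit{anc}$ for proper descendants and ancestors, and $\mathit{free}$ for free nodes to the right. Then
\[
\begin{array}{ll}
\text{distant }\mathit{sib}(v)=\mathit{sib}(r), & \mathit{children}(v)=\{f\}\cup\mathit{sib}(f),\\
\text{distant }\mathit{desc}(v)=\mathit{desc}(f)\cup N(f),\quad & N(v)=\mathit{desc}(r)\cup N(r),\\
\text{distant }\mathit{anc}(v)=\mathit{anc}(p), & \mathit{free}(v)=N(v)\cup\mathit{sib}(p)\cup\mathit{free}(p),
\end{array}
\]
where missing nodes contribute nothing. The regions to the left are symmetric. All unions are disjoint, and the recursion is well founded.

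Give each node \emph{registers} holding its own values and, for each sort, type and region, a multiset of at most $K+K^2$ values. For the region $\{v\}$ this is the value of $v$ under the type of $v$, and is empty under other types. For the other regions we require a sample of the union of the multisets stored for the parts. These requirements can always be met, and they force every stored multiset to be a sample of the true one. The counts of different values can therefore be checked against the registers.

We also check the run of the tree automaton, and the claims that neighbouring siblings have equal values. Each of these \emph{local tests} involves only labels and equalities of registers, at a node and its parent, its first child, or one neighbour.

\smallskip\noindent\emph{Equal values.}
Let $a$ be a value and $t$ a subtree. Call the nodes carrying $a$ the $a$-nodes. The \emph{view} of an $a$-node in $t$ is its label, together with the capped numbers of $a$-nodes of $t$ of each type and position. The \emph{profile} of $a$ in $t$ consists of its sort, the view of the root if that is an $a$-node, and the capped multiset of views of the other $a$-nodes. It is \emph{empty} if there are no $a$-nodes.

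Let $t$ have root $p$ and immediate subtrees $t_1,\dots,t_n$. The position of two nodes from different $t_i$ depends only on the order of the indices, on which of the nodes are roots, and on whether two roots are neighbours. For $a$-nodes, the last fact is visible in the labels. The position of a node of $t_i$ relative to $p$ depends only on whether it is the root of $t_i$. Hence a deterministic finite automaton $\mathcal A$ computes the profile of $a$ in $t$. It reads the nonempty profiles of $a$ in $t_1,\dots,t_n$, and in a final move reads the label of $p$ if $p$ is an $a$-node. Its state is the capped multiset of views in the forest read so far, with the roots marked and the last root distinguished. If $\mathcal A$ reads just one profile, which has no root view, and $p$ is not an $a$-node, then it returns that same profile.

\smallskip\noindent\emph{The system.}
We associate a configuration with each subtree. Its state holds the label of the root, the equalities among the root's registers, and the profiles of the values in these registers. For each nonempty profile without a root view, a counter holds the number of other values with that profile.

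The reader guesses the label and the register equalities of $p$. Its state holds this information for $p$ and for the last child read, including the equalities between their registers. Call the values in these registers \emph{named}. The state also holds the state of $\mathcal A$ for each named value. For each non-initial state of $\mathcal A$, a counter holds the number of unnamed values in that state.

To read a configuration, the reader chooses a sort-preserving partial bijection between the values that it records and those that the input records. It performs the local tests that have become possible. It then advances $\mathcal A$ for every input value with a nonempty profile, starting unmatched values in the initial state. Values that cease to be named move to the counters, or are dropped if they are in the initial state. To produce its output, the reader performs the tests for the absence of further children and applies the final move of $\mathcal A$ to all values.

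Up to isomorphism, a bijection is given by finitely many choices about register values and by a matrix of natural numbers, indexed by states of $\mathcal A$ and profiles. So all relations of the reader are effectively semilinear. They are closed under shifts, because additional values may stay unmatched. The rules are monotone, because an additional counted value of a premise may stay unmatched throughout, and then leaves with its original profile.

By induction on height, $R$ consists exactly of the configurations of trees passing all local tests, except those about the parent and siblings of the root. Given a tree, use its actual equalities as the bijections. Given a derivation, rename the values of the trees for the premises so that they coincide exactly as the bijections prescribe. Finally, let $Y$ say that the root passes the remaining tests, that the tree automaton accepts, and that all views in all occurring profiles agree with the counts claimed in their labels. \qed
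\end{proof}

\section{Semilinear invariants}\label{s:inv}

We now turn to the counter systems.

\begin{theorem}\label{t:inv}
In every unary system and every hedge system, $R$ is tame, and every tame set disjoint from $R$ is disjoint from some semilinear invariant.
\end{theorem}

Call a system \emph{good} if it has these two properties. We run the proof twice, first for unary systems and then for hedge systems, and the second pass uses the first. Each pass is a lexicographic induction on $(d,r)$. Here the \emph{rank} $r$ is the largest dimension of the affine hull of the vectors derivable in one state, or $0$ if $R$ is empty. For $d=0$ there is nothing to prove. The idea is that $R$ fills a large semilinear region, and that the rest is covered by regions of smaller dimension or rank. The argument is not effective, and does not need to be.

Let $\Step(X)$ be the set of pairs $(x,z)$ such that some rule has conclusion $z$, a premise $x$, and all its other premises in $X$. A \emph{step} $x\to z$ is a pair in $\Step(R)$, and its \emph{effect} is $z-x$. The source $x$ need not be derivable. Steps can be raised, $R$ is closed under steps, and every derivable configuration is reached by steps from an axiom.

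\begin{lemma}\label{l:cont}
If $X\subseteq W$ is tame, then so are $\Gamma(X)$ and $\Step(X)$. If one of them is disjoint from a tame set $Y$, it remains so when $X$ is replaced by a suitable semilinear superset.
\end{lemma}

\begin{proof}
For unary systems this follows from Lemma~\ref{l:tame}. For a hedge system, consider the reader configurations reachable with inputs from $X$. They are the derivable configurations of a unary system, so they form a tame set by the first pass. Hence $\Gamma(X)$ is tame. If $\Gamma(X)\cap Y=\emptyset$, this unary system has a semilinear invariant $I'$ with no output in $Y$. The inputs whose reading transitions never leave $I'$ form the required superset.

This argument applies to any reader, whatever the format of its outputs. For $\Step$, apply it to a reader that performs one reading transition silently on an arbitrary $x$, stores $x$ in its state and in additional counters, and outputs $(x,z)$. \qed
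\end{proof}

The following lemma is independent of the induction and is proved in Appendix~\ref{a:amalg}.

\begin{lemma}\label{l:amalg}
In a hedge system, $R$ is amalgamable.
\end{lemma}

\head{Layers.}
A semilinear set $Z\subseteq W$ is \emph{settled} if $R\cap Z$ is tame and, for every tame $Y$ disjoint from $R$, there is a semilinear $I\subseteq Z\setminus Y$ with $\Gamma(I)\cap Z\subseteq I$. Thus the system is good iff $W$ is settled.

For $J\subseteq\{1,\dots,d\}$, let $\N^J$ be the set of vectors in $\N^d$ that vanish outside $J$. A semilinear set $Z$ is a \emph{block} of dimension $|J|$ if $Z+\N^J\subseteq Z$ and the coordinates outside $J$ are bounded on $Z$. A \emph{layering} is a sequence of disjoint blocks $Z_1,\dots,Z_m$ such that every step ending in $Z_j$ starts in $Z_{\le j}=Z_1\cup\dots\cup Z_j$.

The \emph{layer system} $\cS_j$ is obtained from the rules with conclusion in $Z_j$ and premises in $Z_j\cup(R\cap Z_{<j})$, by erasing the premises outside $Z_j$. Its derivable set is $R\cap Z_j$. Moving the bounded coordinates into the state makes it a system of the dimension of $Z_j$. If $R\cap Z_{<j}$ is tame, then $\cS_j$ belongs to the same class as the original system. Indeed, in a reader the erased inputs give silent transitions, which are tame and amalgamable by Lemmas~\ref{l:tame} and~\ref{l:amalg}.

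\begin{lemma}\label{l:layers}
Suppose that each $\cS_j$ is good provided that $R\cap Z_{<j}$ is tame. Then $Z=Z_{\le m}$ is settled.
\end{lemma}

\begin{proof}
By induction on $j$, all $\cS_j$ are good and $X=R\cap Z$ is tame. Let $Y$ be tame and disjoint from $R$. Lemmas~\ref{l:tame} and~\ref{l:cont} give a semilinear $T_m\supseteq X$, disjoint from $Y$, such that every pair of $\Step(T_m)$ ending in some $Z_j$ starts in $Z_{\le j}$.

For $j=m,\dots,1$, choose a semilinear invariant $I_j\subseteq T_j\cap Z_j$ of $\cS_j$. Then $\Gamma(I_j\cup(R\cap Z_{<j}))$ avoids $Z_j\setminus I_j$. By Lemma~\ref{l:cont}, so does $\Gamma(S_j)$ for some semilinear $S_j\supseteq I_j\cup(R\cap Z_{<j})$. Put $T_{j-1}=T_j\setminus(Z_{<j}\setminus S_j)$, which still contains $X$.

Let $I=\bigcup_jI_j$. A rule with premises in $I$ and conclusion in $Z_j$ has its premises in $Z_{\le j}$, hence in $S_j$. So its conclusion is in $I_j$. \qed
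\end{proof}

Upward and downward closed sets are semilinear, by Dickson's lemma. For a downward closed $D\subseteq W$, the \emph{shape} of a configuration $c$ is $\{J:c+\N^J\subseteq D\}$.

\begin{lemma}\label{l:shape}
The configurations of a given shape form a block. Its dimension is less than $d$, unless the shape is empty or contains all sets $J$.
\end{lemma}

\begin{proof}
The set is Presburger definable. Let $J_*$ consist of those $i$ for which the shape is closed under $J\mapsto J\cup\{i\}$. Adding a vector of $\N^{J_*}$ preserves the shape. If $c(i)$ exceeds all entries of the minimal elements of $W\setminus D$, then $i\in J_*$. So the coordinates outside $J_*$ are bounded. A nonempty shape contains $\emptyset$, so if $|J_*|=d$ it contains every $J$. \qed
\end{proof}

\head{Basic systems.}
A configuration is \emph{$B$-deep} if all its entries are at least $B$. A state is \emph{deep} if it has $B$-deep derivable configurations for every $B$. The \emph{step graph} has an edge from $p$ to $q$ for each step from state $p$ to state $q$. We speak of its \emph{walks} and their total effects, and call closed walks \emph{cycles}. Every walk can be executed from every sufficiently deep configuration in its first state.

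A system is \emph{basic} if all its states are deep, its step graph is strongly connected, and one of the following holds.
\begin{itemize}
\item[(U)] It is unary, and its axioms are contained in a linear set $L_0$ that they fill. We write $P_0$ for the periods of $L_0$.
\item[(H)] It is a hedge system with a branching rule, and all its axioms lie in $U^-$. Here $U^-$ is the upward closed set of configurations from which zero or more one-premise rules lead to a premise of a branching rule. We put $P_0=\emptyset$.
\end{itemize}

\begin{lemma}\label{l:basic}
It suffices to carry out the induction step for basic systems.
\end{lemma}

\begin{proof}
Let $D$ be the downward closure of $R$. Shapes can only grow along steps, so ordering them by increasing size gives a layering of $W$. The layer with the empty shape has no derivable configurations, and its system is trivially good. The layer with the full shape consists of the deep states. All other layers have smaller dimension. By Lemma~\ref{l:layers}, we may assume that all states are deep.

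Now every premise can be raised to a derivable one, so every rule gives edges from the states of all its premises to that of its conclusion. The strongly connected components, in topological order, form a layering. Their layer systems are strongly connected, have deep states, and have rank at most $r$. So we may also assume strong connectivity.

In the first pass, cover the axioms by finitely many linear sets that they fill, and keep the axioms of one such set at a time. Derivable sets and invariants of the resulting systems combine by union. In each of them either all states are deep, and the system is basic, or none is, and the first paragraph shows that it is good.

In the second pass, a system without branching rules is unary by Lemma~\ref{l:cont}, hence good. Otherwise, let $\cS'$ keep only the axioms in $U^-$, together with all other rules. Let $\cS''$ consist of the remaining axioms and the one-premise rules. The system $\cS''$ is unary. The system $\cS'$ derives all of $R\cap U^-$, and $U^-$ contains all sufficiently deep configurations and all premises of branching rules. So $\cS'$ has the same steps and is basic. The set $R$ is the union of the two derivable sets. If $I'$ and $I''$ are invariants of $\cS'$ and $\cS''$, then $I'\cup(I''\setminus U^-)$ is an invariant of the whole system. \qed
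\end{proof}

\head{The cone of cycles.}
Fix a basic system. Let $\Lambda\subseteq\Z^d$ be the group, and $C\subseteq\R^d$ the closed convex cone, generated by $P_0$ and the effects of all cycles. Let $V$ be their common span, and let $\ri$ denote the interior relative to $V$. Any cycle can be inserted any number of times into a fixed cycle through all states. So $\Lambda$ and $C$ do not change if we use only cycles through all states. In particular, for every state $q$, the convex cone generated by $P_0$ and the cycles through $q$ has closure $C$, and therefore contains $\ri C$.

\begin{lemma}\label{l:geom}
\begin{enumerate}
\item[(a)] There is a set $W_\Lambda\supseteq R$, given by one coset of $\Lambda$ for each state, such that every step has both ends or neither end in $W_\Lambda$.
\item[(b)] $V$ contains a strictly positive vector, and $\dim V\le r$.
\item[(c)] The vectors of $R$ lie in $F+C$ for some finite set $F$.
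\item[(d)] If $\Step(R)$ is tame, then $C$ is a rational polyhedral cone.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $c_q$ be the effect of a fixed walk from a fixed state to $q$. The \emph{offset} $v-c_q \bmod\Lambda$ of a configuration $(q,v)$ is preserved by steps. It remains to see that all axioms have the same offset, which is clear in case (U). In case (H), an axiom $b$ leads to a premise $y$ of a branching rule. Let $c$ be a sufficiently deep derivable configuration, and raise the other premises to configurations reached by steps from $c$. All premises are now derivable, so they have the offset of the conclusion. Thus $b$ has the offset of $c$. The same $c$ serves for any two axioms.

(b) Differences of derivable configurations in one state lie in $\Lambda$, and some are strictly positive. Fix a state $q$, namely that of $L_0$ in case (U). Every effect of a cycle through $q$, and every element of $P_0$, is such a difference in state $q$.

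(c) Every walk is closed to a cycle by one of finitely many fixed walks, so it suffices to consider axioms. Case (U) is clear. In case (H), an axiom is $b+u$, where $u\ge0$ and $b$ is one of the finitely many minimal elements of $U^-$. Fix a branching rule with a premise $y$ to which $b$ leads, and raise its other premises to derivable ones. Since $y+u$ is derivable, raising $y$ by $u$ gives a step from another premise. Its effect is $u$ plus a constant depending only on $b$. Close this step to a cycle.

(d) Cover the steps by finitely many linear sets that they fill. For an interior direction $(\xi,\zeta)$ of one of them, there are steps with effect $n(\zeta-\xi)+O(1)$, so $\zeta-\xi\in C$. As $C$ is closed, the same holds for every period $(\xi,\zeta)$. By Dickson's lemma, every step is obtained by adding periods to one of finitely many steps. Hence $C$ is generated by $P_0$, the vectors $\zeta-\xi$, and the simple cycles made of these finitely many steps. \qed
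\end{proof}

\begin{lemma}\label{l:fill}
There is $B_0$ such that, for every $B_0$-deep $x\in W_\Lambda$ and every $w\in\Lambda\cap\N^d\cap\ri C$, we have $x+nw\in R$ for all large $n$.
\end{lemma}

\begin{proof}
For each state $q$ and each set $J$ of coordinates, fix a cycle through $q$ whose effect is strictly negative on $J$, if there is one. Choose $B_0$ so that all these cycles can be executed from $B_0$-deep configurations.

Let $x$ have state $q$, and let $J=\{i:w(i)=0\}$. Take a strictly positive rational $p\in V$. For small rational $\varepsilon>0$, the vector $w-\varepsilon p$ is in $\ri C$ and is negative on $J$. It is a nonnegative combination of cycles through $q$ and of vectors of $P_0\subseteq\N^d$. So a cycle was fixed for $q$ and $J$. Let $g$ be its effect.

Choose effects of cycles through $q$ that generate $\Lambda$ together with $P_0$. Subtracting from $w$ a small multiple of the sum of all these generators leaves it in $\ri C$. So, after adding further cycles, some positive multiple of $w$ equals $\alpha+\sum_{i=1}^l a_ig_i$. Here the $g_i$ are effects of cycles through $q$ that generate $\Lambda$ with $P_0$, the $a_i$ are positive integers, and $\alpha$ is a positive integer combination of all of $P_0$. Treating the residues of $n$ separately, we may assume that this multiple is $w$.

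Choose $\beta$ so that the cycles of the $g_i$ can be executed from every configuration within distance $\sum_i\|g_i\|_\infty$ of a real vector with all entries at least $\beta$. Take a $\beta$-deep $c\in R$ in state $q$, and $k\in\N$ such that $x-kg$ is at least $\beta$ on $J$. Write
\[
x-kg-c=\lambda+\textstyle\sum_ib_ig_i,\qquad \lambda\in\Z P_0,\quad b_i\in\Z .
\]
For large $n$, the configuration $c'=c+\lambda+n\alpha$ is derivable and $c'\ge c$. This is trivial in case (H). In case (U), add $\lambda+n\alpha\in\N P_0$ to the axiom from which $c$ is derived, using that the axioms fill $L_0$.

For large $n$, also $c''=x+nw-kg$ is $\beta$-deep, and $c''-c'=\sum_in_ig_i$ with $n_i=b_i+na_i\ge0$. Execute the cycles so that at time $t\in[0,1]$ the $i$-th has been used $\lfloor tn_i\rfloor$ times, breaking ties arbitrarily. Between cycles we stay within $\sum_i\|g_i\|_\infty$ of the segment from $c'$ to $c''$. Hence $c''\in R$. Finally, for large $n$ all configurations $x+nw-jg$ with $0\le j\le k$ are $B_0$-deep. So $k$ executions of the fixed cycle lead from $c''$ to $x+nw$. \qed
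\end{proof}

In case (H) the steps depend on $R$, so Lemma~\ref{l:geom}(d) cannot be applied yet. The next lemma breaks this circle. In case (U) it holds with $C'=C$, and case (H) is proved in Appendix~\ref{a:cone}.

\begin{lemma}\label{l:cone}
There is a rational polyhedral cone $C'$ with $C\subseteq C'\subseteq V$ and $C'\cap\R_{\ge0}^d\subseteq C$.
\end{lemma}

\head{Regions of smaller dimension or rank.}
Let $U_B$ be the set of configurations reached by zero or more steps from $B$-deep configurations, whether derivable or not. It is upward closed and closed under steps.

\begin{lemma}\label{l:small}
\begin{enumerate}
\item[(a)] For every $B$, the set $W\setminus U_B$ is settled.
\item[(b)] Let $h$ be an integer linear form, nonnegative on $C$ and not identically zero on $V$. There are integers $a_q$ such that $\hat h(q,v)=h(v)+a_q$ is nonnegative on $R$ and does not decrease along steps. For every $N$, the set $\{0\le\hat h\le N\}$ is settled.
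\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take shapes with respect to $D=W\setminus U_B$. They can only shrink along steps, and none is full. Ordering the nonempty ones by decreasing size gives a layering of $D$ by blocks of dimension less than $d$. Apply Lemma~\ref{l:layers} and the induction hypothesis.

(b) Let $-a_q$ be the least value of $h$ on the effects of walks from a fixed state to $q$. It exists because $h$ is nonnegative on cycles. Then $\hat h$ does not decrease along steps. By Lemma~\ref{l:geom}(c), adding a common constant to all $a_q$ makes it nonnegative on $R$.

Form a system with states $Q\times\{0,\dots,N\}$. It has the rule
\[
((x_1,n_1),\dots,(x_k,n_k);(z,n))
\]
whenever $(x_1,\dots,x_k;z)$ is a rule and $\hat h(z)-n=\sum_i(\hat h(x_i)-n_i)$. This equation is preserved by raising. A reader can check it with two additional counters, so the new system is in the same class. Its derivable configurations are the pairs $(z,\hat h(z))$ with $z\in R$ and $\hat h(z)\le N$. In each state they lie in a coset of $V\cap\ker h$, so the rank is less than $r$, and the new system is good. Hence $R\cap\{\hat h\le N\}$ is tame. If $I'$ is a semilinear invariant avoiding $Y\times\{0,\dots,N\}$, then $\{z:(z,\hat h(z))\in I'\}$ is the required set. \qed
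\end{proof}

\head{The induction step.}
Write $C'=\{v\in V:h(v)\ge0\text{ for all }h\in H\}$, where $H$ is a finite set of integer forms, none identically zero on $V$. Put $U=U_{B_0}$ and
\[
W^+=\{c\in W_\Lambda:\hat h(c)\ge0\text{ for all }h\in H\}\supseteq R .
\]
Let $L\subseteq W^+\cap U$ be linear. Its periods lie in $\Lambda$, and each $h\in H$ is nonnegative on them. So one of the following holds.
\begin{itemize}
\item[(i)] Some $h\in H$ vanishes on all periods, and $\hat h$ is constant on $L$.
\item[(ii)] All interior directions of $L$ lie in $\ri C'$.
\end{itemize}
If all interior directions lie in $\ri C$, then $R$ fills $L$. Indeed, each $z\in L$ is reached by steps from a $B_0$-deep $x\in W_\Lambda$. Lemma~\ref{l:fill} gives $x+nw\in R$ for large $n$, and raising the steps gives $z+nw\in R$.

\begin{lemma}\label{l:Rtame}
$R$ is tame.
\end{lemma}

\begin{proof}
Let $S$ be semilinear. Lemma~\ref{l:small}(a) provides a cover of $(R\cap S)\setminus U$. Split $S\cap W^+\cap U$ into linear sets $L$. It suffices to show that each $L$ is filled by $R$ or contained in a settled set. In case (i), use Lemma~\ref{l:small}(b). In case (ii), let $J$ be the set of coordinates that are constant on $L$.

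Suppose that some cycle has an effect $g$ that is strictly negative on $J$. Let $w$ be an interior direction. For small $\varepsilon>0$, the vector $w-\varepsilon g$ is strictly positive and lies in $\ri C'$. By Lemma~\ref{l:cone} it lies in $\ri C$, and hence so does $w$. Thus $R$ fills $L$.

If there is no such cycle, then $L\cap U_B=\emptyset$ for large $B$. Indeed, a walk from a $B$-deep configuration to $L$, closed by a fixed walk, would be such a cycle. So $L$ lies in the settled set $W\setminus U_B$. \qed
\end{proof}

\begin{lemma}\label{l:Rinv}
Every tame $Y$ disjoint from $R$ is disjoint from a semilinear invariant.
\end{lemma}

\begin{proof}
By Lemmas~\ref{l:Rtame}, \ref{l:cont} and~\ref{l:geom}(d), the cone $C$ is rational polyhedral. So we may now take $C'=C$, and then $R$ fills $L$ whenever (ii) holds. Every step $(x,z)$ satisfies the semilinear condition
\[
(x\in W_\Lambda\Rightarrow z\in W_\Lambda)\ \wedge\ (x\in U\Rightarrow z\in U)\ \wedge\ \textstyle\bigwedge_{h\in H}\hat h(x)\le\hat h(z).\tag{$*$}
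\]
By Lemma~\ref{l:cont}, it holds on $\Step(T)$ for some semilinear $T\supseteq R$. Enlarge $Y$ by the complement of $T$.

Cover $Y\cap W^+\cap U$ by finitely many linear subsets of $W^+\cap U$ filled by $Y$. None of them is filled by $R$, so all satisfy (i). Hence there is $N$ such that each point of $Y\cap W^+\cap U$ has $\hat h\le N$ for some $h\in H$. Let $I_0\subseteq W\setminus U$ and $I_h\subseteq\{0\le\hat h\le N\}$ be the sets avoiding $Y$ that Lemma~\ref{l:small} provides. Put
\[
I=W^+\cap(U\cup I_0)\cap\bigcap_{h\in H}\bigl(\{\hat h>N\}\cup I_h\bigr).
\]
This set is semilinear and avoids $Y$, so $I\subseteq T$.

Consider a rule with premises in $I$ and conclusion $z$. Each premise satisfies $(*)$ with $z$. Thus $z\in W^+$, which also holds when $z$ is an axiom. If $z\notin U$, then all premises are outside $U$, hence in $I_0$, and so $z\in I_0$. If $\hat h(z)\le N$, then all premises are in $I_h$, and so $z\in I_h$. Therefore $z\in I$. \qed
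\end{proof}

This completes the induction and the proof of Theorem~\ref{t:inv}.

\head{Procedure and decidability.}
It remains to search for derivations and invariants.

\medskip\noindent
{\bf Procedure} {\tt hedge-reach-test}\\
{\bf input:} a semilinear hedge system and a semilinear set $Y\subseteq W$\\
Run the following two searches in parallel.
\begin{itemize}
\item Enumerate derivations, and {\bf accept} if one ends in $Y$.
\item Enumerate semilinear sets $I\subseteq W\setminus Y$ and $I'\subseteq M$. {\bf Reject} if $I'$ contains the initial configuration, is closed under silent transitions and under reading inputs from $I$, and has all its outputs in $I$.
\end{itemize}

The second test is a Presburger sentence, and it implies that $I$ is an invariant. If $R\cap Y=\emptyset$, then Theorem~\ref{t:inv} provides $I$, and the proof of Lemma~\ref{l:cont}, applied to $I$ and its complement, provides $I'$. So exactly one search succeeds.

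\begin{corollary}\label{c:dec}
It is decidable whether a semilinear hedge system derives a configuration in a given semilinear set.
\end{corollary}

Together with Lemmas~\ref{l:binary} and~\ref{l:data}, this proves Theorem~\ref{t:logic}.

Every monotone semilinear set of rules with boundedly many premises is a hedge system, since a reader can copy each input to separate counters. This covers BVASS. It also covers EBVASS, whose rules may additionally remove the same arbitrary amount from a counter of each premise and add it to a counter of the conclusion.

It covers pushdown vector addition systems too, in their usual presentation by context-free grammars over vectors. Let $(X,u,v)$ mean that the nonterminal $X$ generates a run from $u$ to $v$. A terminal production $X\to a$ gives the axioms $(X,u,u+a)$. A production $X\to X_1X_2$ gives the rules
\[
\bigl((X_1,u,v+w),\ (X_2,u'+w,v');\ (X,u+u',v+v')\bigr)
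\]
for all nonnegative vectors $u,v,w,u',v'$.

\section{Future work}

The main remaining question is complexity. Both logics are Ackermann-hard, and we do not know whether an Ackermannian upper bound holds. Our proof cannot give one as it stands, because the invariants come from well-quasi-orders on derivations. Theorem~\ref{t:logic} also keeps $\sim$ and $\com$ in separate conjuncts, and we do not know whether they can be mixed in one counting formula. Finally, our arguments concern only finite trees.

\begin{thebibliography}{99}
\bibitem{BCK} B.~Bednarczyk, W.~Charatonik, E.~Kiero\'nski. Extending two-variable logic on trees. CSL 2017. arXiv:1611.02112.
\bibitem{BBCKLMW} S.~Benaim, M.~Benedikt, W.~Charatonik, E.~Kiero\'nski, R.~Lenhardt, F.~Mazowiecki, J.~Worrell. Complexity of two-variable logic on finite trees. ACM Trans. Comput. Log. 17(4), 2016.
\bibitem{BLS3} C.~Bizi\`ere, J.~Leroux, G.~Sutre. A forward-only construction of semilinear inductive invariants for VAS. arXiv:2606.27166, 2026.
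\bibitem{BLS1} C.~Bizi\`ere, J.~Leroux, G.~Sutre. Solving the reachability problem for branching vector addition systems via semilinear inductive invariants. arXiv:2607.09558, 2026.
\bibitem{BLS2} C.~Bizi\`ere, J.~Leroux, G.~Sutre. Bridging the gap between plain VASS and branching VASS. arXiv:2609.15869, 2026.
\bibitem{BDMSS} M.~Boja\'nczyk, C.~David, A.~Muscholl, T.~Schwentick, L.~Segoufin. Two-variable logic on data words. ACM Trans. Comput. Log. 12(4), 2011.
\bibitem{BMSS} M.~Boja\'nczyk, A.~Muscholl, T.~Schwentick, L.~Segoufin. Two-variable logic on data trees and XML reasoning. J. ACM 56(3), 2009.
\bibitem{CKM} W.~Charatonik, E.~Kiero\'nski, F.~Mazowiecki. Satisfiability of the two-variable fragment of first-order logic over trees. arXiv:1304.7204, 2013.
\bibitem{CW} W.~Charatonik, P.~Witkowski. Two-variable logic with counting and a linear order. arXiv:1604.06038, 2016.
\bibitem{CO} W.~Czerwi\'nski, \L.~Orlikowski. Reachability in vector addition systems is Ackermann-complete. FOCS 2021.
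\bibitem{EVW} K.~Etessami, M.~Vardi, T.~Wilke. First-order logic with two variables and unary temporal logic. Inf. Comput. 179(2), 2002.
\bibitem{GS} S.~Ginsburg, E.~Spanier. Semigroups, Presburger formulas, and languages. Pacific J. Math. 16(2), 1966.
\bibitem{GKV} E.~Gr\"adel, P.~Kolaitis, M.~Vardi. On the decision problem for two-variable first-order logic. Bull. Symb. Log. 3(1), 1997.
\bibitem{GCL} R.~Guttenberg, W.~Czerwi\'nski, S.~Lasota. Reachability and related problems in vector addition systems with nested zero tests. arXiv:2502.07660, 2025.
\bibitem{GKM} R.~Guttenberg, E.~Keskin, R.~Meyer. PVASS reachability is decidable. arXiv:2504.05015, 2025.
\bibitem{JSD} F.~Jacquemard, L.~Segoufin, J.~Dimino. $\mathrm{FO}^2(<,+1,\sim)$ on data trees, data tree automata and branching vector addition systems. Log. Methods Comput. Sci. 12(2:3), 2016.
\bibitem{Jan} P.~Jan\v{c}ar. Decidability of a temporal logic problem for Petri nets. Theor. Comput. Sci. 74(1), 1990.
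\bibitem{Ler11} J.~Leroux. Vector addition system reachability problem: a short self-contained proof. POPL 2011.
\bibitem{Ler12} J.~Leroux. Vector addition systems reachability problem (a simpler solution). Turing-100, 2012.
\bibitem{Ler21} J.~Leroux. The reachability problem for Petri nets is not primitive recursive. FOCS 2021.
\bibitem{LS} J.~Leroux, S.~Schmitz. Reachability in vector addition systems is primitive-recursive in fixed dimension. LICS 2019.
\bibitem{NW} C.~St.~J.~A.~Nash-Williams. On well-quasi-ordering finite trees. Proc. Cambridge Philos. Soc. 59, 1963.
\bibitem{PH} I.~Pratt-Hartmann. Complexity of the two-variable fragment with counting quantifiers. J. Log. Lang. Inf. 14(3), 2005.
\end{thebibliography}

\appendix

\section{Proof of Lemma~\ref{l:tame}}\label{a:tame}

We first observe that if $X$ fills $L$, and $L'\subseteq L$ is a linear set of the same dimension, then $X$ fills $L'$. Indeed, the cone of periods of $L'$ lies in that of $L$ and has the same span. So an interior direction $w$ of $L'$ has a multiple $mw$ that is an interior direction of $L$. Apply filling to the points $x+jw$ with $0\le j<m$.

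The claims about semilinear sets and unions are immediate. For projections, cover the intersection of $X$ with the preimage of $S$, and project the cover. In the remaining cases it suffices to work inside one linear set $L$.

\smallskip\noindent\emph{Intersection.}
We use induction on $\dim L$. Cover $X\cap L$ by linear sets $L_i\subseteq L$ filled by $X$, and cover $Y\cap L_i$ by linear sets $L_{ij}\subseteq L_i$ filled by $Y$. If $\dim L_{ij}=\dim L_i$, then $X\cap Y$ fills $L_{ij}$. Otherwise apply the induction hypothesis to $L_{ij}$.

\smallskip\noindent\emph{Separation.}
If $X$ and $Y$ are disjoint, then every $L_{ij}$ above has dimension less than $\dim L$. By induction there are semilinear $S_{ij}\subseteq L_{ij}$ containing $X\cap L_{ij}$ and avoiding $Y$. The union of the $S_{ij}$ and of the sets $L_i\setminus\bigcup_jL_{ij}$ contains $X\cap L$ and avoids $Y$.

\smallskip\noindent\emph{Product.}
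Given closure under intersection, it suffices to show that $\pi^{-1}(X)$ is tame for a projection $\pi$. We use induction on $\dim\pi(L)$. Cover $X\cap\pi(L)$ by linear sets $L_i\subseteq\pi(L)$ filled by $X$, and split $L\cap\pi^{-1}(L_i)$ into linear sets $L'$. If $\dim\pi(L')=\dim L_i$, then $X$ fills $\pi(L')$, so $\pi^{-1}(X)$ fills $L'$. Otherwise apply the induction hypothesis to $L'$. \qed

\section{Proof of Lemma~\ref{l:amalg}}\label{a:amalg}

A \emph{derivation} $t$ is a run of the reader together with a derivation of each input. Its output is denoted $\val(t)$. Fix wqos witnessing that the three relations of the reader are amalgamable. We regard $t$ as a word of \emph{letters}, one for each transition and a last one for the output. A letter is an element of the corresponding wqo, and a reading letter also carries the derivation of its input.

We define two quasi-orders by simultaneous recursion. We write $s\sqsubseteq t$ if $s\preceq t'$ for some subderivation $t'$ of $t$, possibly $t$ itself. Letters of the same sort are compared in their wqo, and for reading letters we also require $\sqsubseteq$ between the derivations of the inputs. We write $s\preceq t$ if the word of $s$ embeds in that of $t$, each letter being mapped to a larger or equal one. The last letters are then matched. With the embedding fixed, we call $t$ an \emph{extension} of $s$.

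Both relations are wqos, by the argument of Nash-Williams \cite{NW}. If $\sqsubseteq$ had a bad sequence, take a minimal one. The derivations of the inputs of its members are well-quasi-ordered by $\sqsubseteq$, and hence so are the letters of its members. Higman's lemma then gives two members related by $\preceq$, a contradiction. Thus $\sqsubseteq$ is a wqo, and by Higman's lemma so is $\preceq$.

Let $c_j$ be the source of the $j$-th letter of $s$. In an extension of $s$, the \emph{$j$-th gap} is the path of unmatched letters just before the image of this letter. It leads from $c_j+u_j$ to $c_j+v_j$. Here $v_j\ge0$ is the increase of the source of the $j$-th letter, and $u_j\ge0$ is the increase of the target of the preceding letter, with $u_1=0$.

For two extensions $t',t''$ of $s$ we construct, by induction on $s$, an extension called their \emph{sum}. Each letter of $s$ is replaced by a larger one whose increase is the sum of its increases in $t'$ and $t''$. For the $j$-th gap, choose a point $c_j+a$, with $a\ge0$, on the gap of $t'$; its endpoint will always do. Follow that gap up to this point, shifted by $u_j''$. Then follow the whole gap of $t''$, shifted by $a$. Finish the gap of $t'$, shifted by $v_j''$. This leads from $c_j+u_j'+u_j''$ to $c_j+v_j'+v_j''$, as required. Shifted letters keep their inputs and the derivations of these inputs.

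It remains to derive the inputs of the matched reading letters. Let such a letter of $s$ have input $y$ with derivation $s_1$. Let its images have inputs $y+a'$ and $y+a''$. Their derivations contain extensions of $s_1$, with values $y+b'$ and $y+b''$. By induction, the sum of these extensions has value $y+b'+b''$. On top of it put the steps leading from $y+b'$ to $y+a'$, raised by $b''$. Then add the steps leading from $y+b''$ to $y+a''$, raised by $a'$. This derives $y+a'+a''$ by a derivation that is $\sqsupseteq s_1$.

The sum has value $\val(t')+\val(t'')-\val(s)$. So $\preceq$ and $\val$ witness that $R$ is amalgamable. \qed

\section{Proof of Lemma~\ref{l:cone}}\label{a:cone}

We are in case (H), and we keep the notation of Appendix~\ref{a:amalg}. For a run or a derivation, let $\net$ denote its output minus the sum of its inputs. Increases of $\net$ add up in sums of extensions. The cone $C$ contains a strictly positive vector: take a branching rule, raise all premises but one to very deep derivable configurations, and close the resulting step to a cycle.

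\head{The generators.}
Let $\mathcal B$ be a finite set of derivations such that every derivation extends one of them. For $t_0\in\mathcal B$ and each $j$, consider all reading letters that occur in the $j$-th gap of some extension of $t_0$. Choose finitely many of them, the \emph{base letters} of this gap, such that each of the others is above a chosen one. Let $G\subseteq R$ be the finite set of inputs of base letters.

Consider runs with arbitrary inputs, in which some inputs are declared \emph{heavy} and all others belong to $G$. Let $A$ be the set of triples $(z,\eta,m)$, where $z$ is the output vector of such a run, $\eta$ is the sum of its heavy inputs, and $m$ is their number. A reader with additional counters can output these triples, so $A$ is tame by the proof of Lemma~\ref{l:cont}. Call $(z,\eta)$ \emph{asymptotic} if $(z,\eta,0)=\lim a_n/\lambda_n$ for some $a_n\in A$ and $\lambda_n\to\infty$.

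Cover $A$ by finitely many linear sets that it fills. Let $E_0$ consist of the vectors $z-\eta$ for their periods of the form $(z,\eta,0)$. Each such $(z,\eta)$ is asymptotic, since periods are limits of rescaled interior directions. Conversely, an asymptotic pair gives a point $(z,\eta,0)$ in the cone of periods of one of these sets. Only periods with last coordinate $0$ can contribute to it, so $z-\eta\in\cone(E_0)$.

A \emph{pointed} derivation has one of the inputs of its top run marked. It defines a step from this input to its output. Pointed derivations are well-quasi-ordered by the embeddings that match the marks. Choose finitely many of them such that each other one extends a chosen one. Let $E_1$ be the finite set of effects of the simple cycles formed by their steps. We put $C'=\cone(E_0\cup E_1)$.

\head{Nonnegative vectors of $C'$ lie in $C$.}
We claim that for every asymptotic pair $(z,\eta)$ and every strictly positive $u\in C$,
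\[
z-\eta+\frac{\|\eta\|_1}{\min u}\,u\ \in\ C.\tag{1}
\]
By scaling and continuity, we may assume that $u$ is the effect of a cycle through all states. Then each state $q$ has a configuration $c_q$ with $c_q+\N u\subseteq R$. Take a run with triple $(z_n,\eta_n,m_n)$, and raise each heavy input $x$ to $c_q+\lceil\|x\|_1/\min u\rceil u$, where $q$ is its state. All premises are now derivable. So is the conclusion, which equals
\[
z_n-\eta_n+\frac{\|\eta_n\|_1}{\min u}\,u+O(m_n).
\]
Divide by $\lambda_n$ and use Lemma~\ref{l:geom}(c). This proves (1), and in particular $C'\subseteq V$.

Now let $v\in C'$ be nonnegative. Write $v=v_0+\sum_{i=1}^l(z_i-\eta_i)$, with $v_0\in C$, $l\ge1$, and each $(z_i,\eta_i)$ asymptotic or zero. Fix a strictly positive $p\in C$, and $\varepsilon>0$ with $\varepsilon l\|\eta_i\|_1\le\min p$ for all $i$. For every $u\in C$ with $u\ge p$, (1) gives
\[
u+\varepsilon v=\varepsilon v_0+\sum_{i=1}^l\Bigl(\frac ul+\varepsilon(z_i-\eta_i)\Bigr)\in C .
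\]
Also $u+\varepsilon v\ge p$. Hence $p+n\varepsilon v\in C$ for all $n$, and so $v\in C$.

\head{Gathering inputs.}
Let $t$ extend $s$, and let $\Sigma$ be the set of unmatched reading letters of the top run of $t$. Let $t_\sigma$ be the derivation carried by $\sigma\in\Sigma$. We claim that there are derivations $s_\sigma\sqsubseteq t_\sigma$, with $y_\sigma=\val(s_\sigma)$ in the same state as $\val(t_\sigma)$, such that
\[
\net(t)-\net(s)+\sum_{\sigma\in\Sigma}y_\sigma\ \in\ \cone(E_0).\tag{2}
\]

Let $s$ extend $t_0\in\mathcal B$. Then $t$ extends $t_0$ too, and from now on gaps refer to $t_0$. For $\sigma\in\Sigma$, choose a base letter $\sigma_0\le\sigma$ of its gap, and let $s_\sigma$ be the derivation that $\sigma_0$ carries. As transitions, $\sigma=\sigma_0+(\xi_\sigma,\eta_\sigma,\zeta_\sigma)$ with a nonnegative increase. By amalgamability, $\sigma_0+k(\xi_\sigma,\eta_\sigma,\zeta_\sigma)$ is a reading transition for every $k$.

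We first create spare counter values, in the manner of Leroux's intraproductions \cite{Ler12}. Let $m$ be the source of $\sigma_0$. The gap of $t$ containing $\sigma$ is a path
\[
c+u\ \longrightarrow\ m+\xi_\sigma\ \longrightarrow\ c+v .
\]
The same gap of some extension $t_1$ of $t_0$ is a path $c+u_1\to m\to c+v_1$. In the sum of $t$ and $t_1$, traverse shifted copies of the four pieces in the order
\[
c{+}u{+}u_1\to m{+}\xi_\sigma{+}u_1\to c{+}v_1{+}\xi_\sigma{+}u_1\to m{+}\xi_\sigma{+}v_1\to c{+}v{+}v_1 .
\]
We obtain an extension of $t_0$ whose gap passes through $c+a$ with $a\ge\xi_\sigma$. Take $k$ copies of this extension for each $\sigma$ and sum them, always inserting at these points. The result $\pi_k$ has $O(k)$ inputs, and its inputs and output have total size $O(k)$. Each of its gaps passes through a point $c_j+a_j$ with $a_j\ge k\sum\xi_\sigma$, the sum ranging over the letters of $\Sigma$ in that gap.

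Next, sum $k^2$ copies of $t$ as extensions of $s$. The result $t^{(k)}$ extends $s$, hence $t_0$, and has $k^2$ shifted copies of each $\sigma\in\Sigma$ in the gap of $\sigma$. Form the sum of $\pi_k$ and $t^{(k)}$ as extensions of $t_0$, inserting the gaps of $t^{(k)}$ at the points $c_j+a_j$.

In the top run of this sum, divide the copies of each $\sigma$ into $k$ consecutive groups of size $k$. In each group, replace the first copy by $\sigma_0+k(\xi_\sigma,\eta_\sigma,\zeta_\sigma)$ and the others by $\sigma_0$, all suitably shifted. At any moment, this changes the counters of the reader by $\sum_\sigma\ell_\sigma(\zeta_\sigma-\xi_\sigma)$. Here $0\le\ell_\sigma<k$, and $\ell_\sigma=0$ between the groups of $\sigma$. The surplus $a_j$ therefore keeps every transition enabled, including the first of each group. So we obtain a run, with the same output and the same sum of inputs as before.

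Declare heavy all inputs of this run except those read by the copies replaced by $\sigma_0$. Its triple $(z_k,\eta_k,m_k)\in A$ has $m_k=O(k)$ and $z_k,\eta_k=O(k^2)$, and
\[
z_k-\eta_k=k^2\Bigl(\net(t)-\net(s)+\sum_\sigma y_\sigma\Bigr)+O(k).
\]
Divide by $k^2$ and pass to a convergent subsequence. This proves (2).

\head{Cycles lie in $C'$.}
If $t$ extends $s$, and $x_i\le x_i'$ are the inputs of the matched reading letters, then
\[
\begin{split}
\val(t)-\val(s)={}&\Bigl(\net(t)-\net(s)+\sum_\sigma y_\sigma\Bigr)\\
&+\sum_\sigma\bigl(\val(t_\sigma)-y_\sigma\bigr)+\sum_i(x_i'-x_i).
\end{split}\tag{3}
\]
For pointed derivations, the difference of the effects of their steps is given by the same formula, without the term of the marked input. We prove two statements by induction on $n$.
\begin{itemize}
\item[$(P_n)$] If $s\sqsubseteq t$, their values have the same state, and $t$ has height at most $n$, then $\val(t)-\val(s)\in C'$.
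\item[$(Q_n)$] A cycle has its effect in $C'$ if, in each of its steps, the other premises have derivations of height at most $n$.
\end{itemize}
Heights are at least $1$, so $(P_0)$ is vacuous.

Assume $(P_n)$, and consider a cycle as in $(Q_n)$. Raise the source of each step to a derivable configuration, which leaves the effect unchanged. The step then comes from a pointed derivation, which extends one of the chosen ones. By (2), (3) and $(P_n)$, the two effects differ by an element of $C'$. The chosen steps form a cycle through the same states, and it decomposes into simple cycles. This gives $(Q_n)$.

Now let $s\sqsubseteq t$ be as in $(P_{n+1})$, with $s\preceq t'$ for a subderivation $t'$ of $t$. By (2), (3) and $(P_n)$, we have $\val(t')-\val(s)\in C'$. The branch from $t'$ up to $t$ is a cycle to which $(Q_n)$ applies. This gives $(P_{n+1})$.

Thus $C'$ contains the effects of all cycles. It is closed, so $C\subseteq C'$. \qed

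\end{document}
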